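\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\title[Rigidity of quantum cohomology]{Holomorphic spheres in Hamiltonian fibrations: rigidity of quantum cohomology}
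\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that big quantum cohomology is rigid in Hamiltonian families. For any Hamiltonian fibration with closed fiber over any finite complex, a change of the bulk parameter turns the fiberwise quantum product into the quantum product of the fiber. The proof joins the base to a point by a family of chains of spheres, and compares the quantum products at the two ends.

For Calabi--Yau fibers, this gives a K\"unneth formula for the quantum cohomology ring. If the fiber has no genus zero Gromov--Witten invariants, it shows that the rational cohomology ring of the total space is a tensor product.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we determine the fiberwise quantum product of an arbitrary Hamiltonian fibration. Gromov--Witten invariants are defined for families of closed symplectic manifolds, and commute with pullback; a construction in this generality is given by Parker in \cite{vfc}. So, if $P\to B$ is a bundle with fiber $(M,\omega)$ and structure group $\Ham(M,\omega)$, counting holomorphic spheres in the fibers gives a quantum product on $H^*(P)$, linear over $H^*(B)$. This deforms the quantum cohomology of $M$, with $H^*(B)$ as the ring of parameters. One way to write down such a deformation is to take the big quantum product of $M$, and substitute for its parameter a class with coefficients in $H^{>0}(B)$. We prove that every Hamiltonian fibration gives a deformation isomorphic to one of these.

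The study of Hamiltonian fibrations by holomorphic curves began with Seidel's count of sections over $S^2$ in \cite{seidel}. Lalonde, McDuff and Polterovich \cite{LMP} and McDuff \cite{mcduff} deduced that the rational cohomology of such a fibration over $S^2$ splits additively. McDuff also gave conditions, in terms of the vanishing of Gromov--Witten invariants, under which it splits as a ring. In \cite{LM}, Lalonde and McDuff asked whether additive splitting holds over every base, and proved it for many. Further cases are in \cite{kedra,hyvrier} and, with torsion coefficients, in \cite{AMS,BP,BPX}. Fiberwise Gromov--Witten invariants were studied by L\^e and Ono \cite{LO} and K\k{e}dra \cite{kedra}, and higher analogues of Seidel's classes by Savelyev \cite{savelyev}. For compact structure groups, Teleman's picture in \cite{teleman} suggests that equivariant parameters should act through logarithms of Seidel elements. We know of no earlier description of the product for a general fiber and base.

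\

The proof has a topological half and an algebraic half. Transporting information along rational curves in the base is the method of \cite{LM,BPX}, but a general base has no such curves. In section \ref{chain section} we show that continuous ones suffice: every finite simply connected complex is dominated by a family of chains of spheres starting at a base point. The existence of this family comes from Goodwillie's theorem \cite{goodwillie} on the equivariant cohomology of free loop spaces. We may take the family of chains to be holomorphic, over a noncompact base, although its map to $B$ is only continuous.

Pulling $P$ back to this family gives a symplectic manifold $Y$ with two divisors, one at each end of the chains. In section \ref{ends section} we find a direct factor of the quantum cohomology of $Y$ which is equivalent to the quantum cohomology of either divisor. The comparison uses a substitution which is the classical limit of the hypergeometric modification in the quantum Lefschetz theorem \cite{CG}. Isolating a factor by an eigenvalue is familiar from the work of Iritani and Koto on projective bundles \cite{IK}. Here there is no torus action, and we use instead the Poisson structure on the spectral cover, as in \cite{hertling,HMT}; the algebra required is in section \ref{algebra section}. The only analytic input is a list of standard properties of genus zero invariants, which we quote in section \ref{GW section}.

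\

Let us state the results. Throughout, $(M,\omega)$ is closed and connected, and $V=H^*(M;\Q)$ has a homogeneous basis $v_a$ with $v_0=1$. Write $t=\sum t^av_a$, where $t^a$ is a formal variable with the parity of $v_a$. Let $\Lambda$ be the field of series $\sum c_iT^{r_i}$ with $c_i,r_i\in\R$ and $r_i\to\infty$. Denote the big quantum product of $M$ by $*^M_t$.

\begin{thm}\label{thm1}
Let $P\to B$ be a Hamiltonian fibration with fiber $M$ over a finite connected CW complex. Put $R=H^*(B;\Lambda)$ and $\m=H^{>0}(B;\Lambda)$. The classes $v_a$ extend to $P$, and so identify $H^*(P;\Lambda)$ with $R\otimes V$. Let $*^P_t$ be the fiberwise big quantum product. Then there is an even element $\phi\in R[[t]]\otimes V$, congruent to $t$ modulo $\m$, so that
\[d\phi(a*^P_tb)=d\phi(a)*^M_{\phi(t)}d\phi(b)\qquad\text{for all }a,b\in R\otimes V.\]
In particular, with $\tau=\phi(0)\in\m\otimes V$, there is an isomorphism of $R$--algebras
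\[\bigl(H^*(P;\Lambda),*^P_0\bigr)\cong\bigl(R\otimes V,*^M_\tau\bigr).\]
\end{thm}

The first assertion is the additive splitting asked for in \cite{LM}. We need it to state the second, and prove it on the way, in Lemma \ref{additive}. Our subject is the product, about which additive splitting says nothing. For example, the $S^2$--bundle associated to an $SU(2)$--bundle has cohomology ring $H^*(B)[x]/(x^2+c_2)$, which is not a product if $c_2\neq0$. Its quantum relation is $x^2+c_2=q$, where $q$ is the weight of the fiber class, and this becomes the product relation when $x$ is rescaled by $(1-c_2/q)^{-1/2}$.

In the next two cases, the class $\tau$ can be removed.

\begin{thm}\label{thm2}
If $c_1(M)$ vanishes on $\pi_2(M)$, then for every $P\to B$ as above there is an isomorphism of graded $H^*(B;\Lambda)$--algebras
\[\bigl(H^*(P;\Lambda),*^P_0\bigr)\cong H^*(B;\Lambda)\otimes_\Lambda\bigl(H^*(M;\Lambda),*^M_0\bigr).\]
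\end{thm}

\begin{thm}\label{thm3}
Suppose that the primary genus zero Gromov--Witten invariants of $M$ vanish in all nonzero classes. Then for every $P\to B$ as above, there is an isomorphism of graded $H^*(B;\Q)$--algebras
\[H^*(P;\Q)\cong H^*(B;\Q)\otimes H^*(M;\Q),\]
with the cup product on both sides. If $\dim M=2n$, the coupling class $c\in H^2(P;\R)$ satisfies $c^{n+1}=0$.
\end{thm}

Theorem \ref{thm3} extends McDuff's ring splitting from $S^2$ to every base. It also produces holomorphic spheres from topology. If any of the characteristic classes $\int_Mc^{n+j}\in H^{2j}(B)$, $j>0$, of Reznikov \cite{reznikov} is nonzero for some Hamiltonian fibration, then $M$ has a nonzero genus zero invariant in a nonzero class. For fibrations coming from a circle action, McDuff proved in \cite{uniruled} the stronger conclusion that $M$ is uniruled.

All three theorems are deduced in section \ref{final section} from Theorem \ref{chain theorem} and Proposition \ref{ends}.

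\section{Chains of spheres in simply connected spaces}\label{chain section}

In this section, cohomology has rational coefficients and spaces are compactly generated.

\begin{defn}\label{chain}
A chain over a space $A$ is a sequence of hermitian line bundles $L_1,\dots,L_m$ on $A$ with bundle maps $\lambda_i\colon L_i\to L_{i+1}$. Its total space is the subset $C$ of the fiber product of the bundles $\PP(L_i\oplus\C)$ defined by
\[z_{i+1}=\lambda_iz_i,\qquad 1\leq i<m.\]
These equations are read in homogeneous coordinates, so where $\lambda_i=0$ they say that $z_i=\infty$ or $z_{i+1}=0$. The ends of the chain are the sections $\sigma_0=(0,\dots,0)$ and $\sigma_\infty=(\infty,\dots,\infty)$.
\end{defn}

The space $C$ is covered by the open sets where $z_i\neq0$ for $i\leq j$ and $z_i\neq\infty$ for $i>j$. For $0<j<m$, the coordinates $x=1/z_j$ and $x'=z_{j+1}$ identify this set with $\{xx'=\lambda_j\}$. For $j=0$ and $j=m$ it is the total space of $L_1$ and $L_m^{-1}$ respectively. So each fiber of $C$ is a chain of spheres, with one node for each vanishing $\lambda_j$.

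\begin{thm}\label{chain theorem}
Let $(B,b_0)$ be a finite simply connected CW complex. There is a chain $C$ over a finite connected complex $(A,a_0)$, and a continuous map $f\colon C\to B$, so that $f$ equals $b_0$ on $\sigma_0$ and on the fiber over $a_0$, and $f\circ\sigma_\infty\colon A\to B$ is injective on cohomology.
\end{thm}

\subsection{A localization lemma}

Let $\PP=\C P^\infty$, with tautological bundle $L$, and let $u=c_1(L)$. For a simply connected space $B$, let $\mathcal LB$ be the space of pairs $(\ell,\gamma)$, where $\ell\in\PP$ and $\gamma$ is a map to $B$ from the unit circle in $L_\ell$. This is the Borel construction for the rotation action on the free loop space. Goodwillie's theorem \cite[Corollary V.3.3]{goodwillie} says that restricting to the constant loops at a base point gives an isomorphism
\begin{equation}\label{goodwillie}H^*(\mathcal LB)[u^{-1}]\cong\Q[u^{\pm1}].\end{equation}

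We need a version for the universal cover $\X(B)$ of $\mathcal LB$. The fundamental group of $\mathcal LB$ is $\pi_2(B)$. So the constant loops at $b_0$, which form a copy of $\PP$, have one lift $j_\beta\colon\PP\to\X(B)$ for each $\beta\in\pi_2(B)$.

\begin{lemma}\label{localization}
Let $B$ be a finite simply connected complex. If $\alpha\in H^*(\X(B))$ satisfies $j_\beta^*\alpha=0$ for all $\beta$, then $\alpha$ is killed by a power of $u$.
\end{lemma}

\pf
Let $B_n$ be the Postnikov sections of $B$, and put $\X_n=\X(B_n)$. The connectivity of $\X(B)\to\X_n$ tends to infinity with $n$, so $\alpha$ is pulled back from some $\X_n$.

For $n\geq3$, $B_n$ is the homotopy fiber of a map from $B_{n-1}$ to $E=K(\pi_nB,n+1)$. The functor $\mathcal L$ preserves homotopy pullbacks, and $\mathcal LB_n\to\mathcal LB_{n-1}$ is an isomorphism on $\pi_1$. So $\X_n$ is the homotopy pullback of $\X_{n-1}\to\mathcal LE\leftarrow\PP$. These spaces are simply connected and of finite type, so the Eilenberg--Moore theorem \cite{FHT} identifies the cochains of $\X_n$ with the derived tensor product of the cochains of $\X_{n-1}$ and $\PP$ over those of $\mathcal LE$. Inverting $u$ commutes with this tensor product. Applying (\ref{goodwillie}) to $E$, we get
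\[H^*(\X_{n-1})[u^{-1}]\cong H^*(\X_n)[u^{-1}].\]
Therefore $u^N\alpha$ is pulled back from a class $g\in H^*(\X_2)$, for some $N$.

Now $B_2=K(\pi_2B,2)$. Consider the space of pairs consisting of $\ell\in\PP$ and a map to $B_2$ from the unit disk in $L_\ell$. Restriction to the boundary is a fibration over $\mathcal LB_2$ with homotopy discrete fibers, and evaluation at the center is an equivalence with $B_2\times\PP$. So this space is a model for $\X_2$, and $g$ is a polynomial $g(x,u)$ in $u$ and a basis $x_1,\dots,x_r$ of $H^2(B)$. In this model $j_\beta$ is given by the map from the Thom space of $L$ to $B_2$ which has class $\beta$ on each fiber. The Thom class restricts to $u$ on the zero section, so $j_\beta^*x_i=x_i(\beta)u$. Hence $g(x(\beta)u,u)=0$ for all $\beta$. The vectors $x(\beta)$ form a lattice in $\Q^r$, so $g=0$.
\stop

\subsection{Filling families of loops}

From now on, fix $B$ as in Theorem \ref{chain theorem}, and write $\X=\X(B)$. Choose a constant loop at $b_0$ as the base point of $\mathcal LB$, and its lift under $j_0$ as the base point of $\X$. A map from a compact space $A$ to $\mathcal LB$ determines a line bundle on $A$ and a map from its circle bundle to $B$.

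\begin{defn}\label{filling}
Let $(A,a_0)$ be a pointed compact Hausdorff space. A filling of a pointed map $g\colon A\to\mathcal LB$ is a chain over $A$ whose last line bundle $L_m$ is that of $g$, together with a map
\[f\colon\{|z_m|\leq1\}\subset C\longrightarrow B\]
which equals $g$ on $\{|z_m|=1\}$, and equals $b_0$ on $\sigma_0$ and over $a_0$.

A pointed map $Z\to\X$ is fillable if, for every pointed map $A\to Z$ from a compact Hausdorff space, the composite to $\mathcal LB$ has a filling.
\end{defn}

\begin{lemma}\label{moves}
Suppose that $g\colon A\to\mathcal LB$ has a filling. Then a pointed map $g'\colon A\to\mathcal LB$ also has a filling in either of the following cases.
\begin{enumerate}
\item\label{move1} There is a pointed homotopy from $g$ to $g'$.
\item\label{move2} $A$ is the union of closed sets $A'$ and $A''$, so that $g=g'$ on $A'$, and on $A''$ both $g$ and $g'$ consist of constant loops at $b_0$.
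\end{enumerate}
\end{lemma}

\pf
In case (\ref{move1}), identify the line bundles along the homotopy, and use the homotopy to extend $f$ over the annuli $1\leq|z_m|\leq2$. Then divide $z_m$ and $\lambda_{m-1}$ by $2$.

In case (\ref{move2}), let $L_{m+1}$ be the line bundle of $g'$. It equals $L_m$ over $A'$. Extend the identity from $A'$ to a bundle map $\lambda_m\colon L_m\to L_{m+1}$ of norm at most $1$. In the longer chain, $\{|z_{m+1}|\leq1\}$ is the union of two closed sets: the old domain $\{|z_m|\leq1\}$, and the neck $\{|z_m|\geq1,\ |z_{m+1}|\leq1\}$. They meet in the circles $|z_m|=1$. Over $A'$ the neck is just this circle, and over $A''$ we have $f=b_0$ on this circle. So extending $f$ by $b_0$ on the neck over $A''$ gives a continuous map, which is a filling of $g'$.
\stop

The second move inserts a node, after which the line bundle can be changed freely. We use it repeatedly to construct the following fibration.

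\begin{lemma}\label{fibration}
There is a fillable Serre fibration $Z\to\X$, with connected fiber $\Phi$, so that $H^*(j_\beta^*Z)\to H^*(\Phi)$ is surjective for every $\beta$.
\end{lemma}

\pf
Let $Z_0$ be the base point of $\X$. It is fillable, with $m=1$ and $f$ constant. Suppose that $Z_n\to\X$ is fillable and $Z_n$ is path connected. Let $Z_n'\to\X$ be the associated path fibration. It contains $Z_n$ as a closed pointed deformation retract, so it is fillable by Lemma \ref{moves} part (\ref{move1}).

Let $W_n=\coprod_\beta W_{n,\beta}$ be the closed subspace of $Z_n'$ over the constant loops at $b_0$, where $W_{n,\beta}=j_\beta^*Z_n'$. Embed $W_n$ in $W_n\times\PP$ as the graph of its projection to $\PP$, and define
\[Z_{n+1}=Z_n'\cup_{W_n}(W_n\times\PP).\]
Map $W_{n,\beta}\times\PP$ to $\X$ by projecting to the second factor and applying $j_\beta$. The space $Z_{n+1}$ is path connected, and retracts to $Z_n'$ by projecting $W_n\times\PP$ to $W_n$. Given $A\to Z_{n+1}$, apply Lemma \ref{moves} part (\ref{move2}) to this map and its retraction, with $A'$ and $A''$ the inverse images of $Z_n'$ and $W_n\times\PP$. This shows that $Z_{n+1}\to\X$ is fillable.

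Let $Z=\bigcup Z_n$. Every compact subset lies in some $Z_n\subset Z_n'$, so $Z\to\X$ is a fillable Serre fibration. Its fiber is connected, because $Z$ is connected and $\X$ is simply connected.

Every homology class of $j_\beta^*Z$ comes from some $W_{n,\beta}$. The inclusion of $W_{n,\beta}$ factors, over $\PP$, through $W_{n,\beta}\times\PP$, on whose homology cap product with $u$ is surjective. So cap product with $u$ is surjective on $H_*(j_\beta^*Z)$, and multiplication by $u$ is injective on $H^*(j_\beta^*Z)$. The circle bundle of $L$ over $j_\beta^*Z$ is weakly equivalent to $\Phi$, so the Gysin sequence gives the required surjectivity.
\stop

\noindent\emph{Proof of Theorem \ref{chain theorem}: }
The Serre spectral sequence of $Z\to\X$ has $E_2=H^*(\X)\otimes H^*(\Phi)$, because $\X$ is simply connected and of finite type. Invert $u$ in this spectral sequence. By Lemma \ref{localization}, the localized $E_2$ page injects into the product, over $\beta$, of the localized $E_2$ pages of $j_\beta^*Z\to\PP$. All differentials vanish in these, by Lemma \ref{fibration}. By induction on the page, all differentials vanish in the localized spectral sequence of $Z\to\X$.

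Lift the constant loops $B\times\PP\to\mathcal LB$ to $\X$, preserving base points, and let $Z_B\to B\times\PP$ be the pullback of $Z$. Its $E_2$ page, $H^*(B)[u]\otimes H^*(\Phi)$, has no $u$--torsion. Its differentials are linear over $H^*(B)[u]$, and by naturality they vanish on $1\otimes H^*(\Phi)$ after inverting $u$. So, again by induction on the page, they all vanish. In particular $H^*(B)\to H^*(Z_B)$ is injective.

As $Z_B$ is path connected and $H_*(B)$ is finite dimensional, there is a pointed map $A\to Z_B$ from a finite connected complex so that $H_*(A)\to H_*(B)$ is surjective. The composite $A\to Z\to\mathcal LB$ has a filling, whose boundary loops are constant with values given by $A\to B$. Extend the filling over $\{|z_m|\geq1\}$ by these constants.
\stop

\subsection{Holomorphic chains}

\begin{cor}\label{holomorphic}
There is a connected complex manifold $S$ containing no compact curves, a holomorphic chain $C\to S$ with smooth K\"ahler total space, and a continuous map $f\colon C\to B$, with the following properties.
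\begin{enumerate}
\item $f\circ\sigma_0$ is constant, and $f\circ\sigma_\infty$ is injective on cohomology.
\item Some fiber $C_{s_0}$ is a sphere on which $f$ is null-homotopic.
\item $S$ and $C$ have finite dimensional cohomology, and all these data extend to a manifold containing $S$ as a relatively compact open subset.
\end{enumerate}
\end{cor}

\pf
Start with the chain over $A$ from Theorem \ref{chain theorem}. Classify its line bundles by a map $A\to(\C P^N)^m$, and embed $A$ in some $\C^{N'}$. Let $U$ be the product of $\C^{N'}$ with the total space of $\bigoplus\Hom(L_i,L_{i+1})$ over $(\C P^N)^m$. Then $U$ carries a tautological chain $C$, which is quasi-projective, and is smooth by the charts following Definition \ref{chain}. Our chain is its restriction to an embedded copy of $A$.

Extend $f$ by $b_0$ along all of $\sigma_0$. As $B$ is an absolute neighborhood retract and $C\to U$ is proper, $f$ extends to the part of $C$ over a neighborhood $S'$ of $A$. The compact set $A$ projects injectively to $\C^{N'}$, so we may shrink $S'$ until each fiber of $S'\to\C^{N'}$ lies in a coordinate ball. Then $S'$ contains no compact curves.

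Take a proper smooth function $S'\to[0,\infty)$ vanishing on $A$, and a positive regular value of both this function and its pullback to $C$. Let $S$ be the component of the corresponding open sublevel set which contains $A$. Finally, take $s_0$ close to $a_0$ with all $\lambda_i(s_0)\neq0$. Then $f$ is close to a constant on $C_{s_0}$, hence null-homotopic there.
\stop

\section{Quantum products in families}\label{GW section}

This section records the standard facts that we quote. Let $Y\to S$ be a smooth bundle of closed symplectic manifolds, with a family of tamed almost complex structures. Consider the moduli stack of stable genus zero curves in the fibers, with class $\beta$ and marked points $0,\dots,n$. The evaluation map $ev_0$ to $Y$ is proper. The virtual class and its pushforward, defined in \cite[Definitions 4.7 and 5.15]{vfc}, give operations on real cohomology
\begin{equation}\label{operations}m_\beta(a_1,\dots,a_n)=(ev_0)_!(ev_1^*a_1\wedge\dots\wedge ev_n^*a_n)\in H^*(Y).\end{equation}

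We need these operations for a second kind of target. Say that $Y$ is a \emph{target over} $S$ if $(Y,\Omega)$ is a symplectic manifold with a tamed almost complex structure, and a proper holomorphic map to a complex manifold $S$ containing no compact curves. This map may have singular fibers. We use the ordinary moduli stack of stable curves in $Y$. Every such curve lies in a fiber, so Gromov's theorem again shows that $ev_0$ is proper on curves of bounded area, and (\ref{operations}) is defined in the same way.\footnote{The virtual class in \cite{vfc} is constructed for any oriented Kuranishi category that is proper over a base. Here the base is $Y$, with obstruction bundles large enough that $ev_0$ is a submersion. The Kuranishi charts of \cite{evc} are local on the moduli stack. Compactness of the target enters there, and in the proofs of the axioms, only through Gromov compactness; forgetting a point and cutting at a node both keep a curve in its fiber. Gromov--Witten invariants of noncompact targets, with their quantum products, are also constructed in \cite{lu}.}

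In both cases, we assume that our data extend over a neighborhood of a compact closure of $S$, so only finitely many classes $\beta$ of bounded area contribute. The properties we use are the following.

\begin{itemize}
\item[\textbf{Axioms}] The operations $m_\beta$ are graded symmetric and linear over $H^*(S)$, and $m_\beta(a_1,\dots,a_n)$ has degree $\sum\deg a_i-2(n-2)-2c_1(\beta)$. We have $m_0(a,b)=ab$, and $m_0=0$ for $n\geq3$. For $\beta\neq0$, $n\geq1$ and $h\in H^2(Y)$,
\[m_\beta(1,a_1,\dots,a_n)=0,\qquad m_\beta(h,a_1,\dots,a_n)=h(\beta)\,m_\beta(a_1,\dots,a_n).\]
For any multiplicative weights $q^\beta$ for which the sum makes sense, the product
\[a*_tb=\sum_{\beta,n}\frac{q^\beta}{n!}\,m_\beta(a,b,t,\dots,t)\]
is associative.

\item[\textbf{Pullback}] For bundles of closed symplectic manifolds, the operations commute with pullback along maps of the base. They are unchanged by deforming the symplectic and almost complex structures.

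\item[\textbf{Locality}] Let $Y$ be a target over $S$, and let $U\subset Y$ be open. Suppose that a holomorphic submersion $U\to U'$ makes $U$ a bundle of closed symplectic manifolds, and that every genus zero curve of class $\beta$ which meets $U$ lies in a fiber of this bundle. Then $m_\beta$ restricts on $U$ to the fiberwise operation, summed over the fiber classes with image $\beta$.

\item[\textbf{Product}] For $t\in H^*(M)$, the quantum cohomology of $S^2\times M$ is
\[(H^*(M),*^M_t)[h]/(h^2-q^{[S^2]}),\]
where $h$ is dual to a point of $S^2$, and $h*v=h\otimes v$.
\end{itemize}

The first item is the genus zero part of the Kontsevich--Manin axioms; see \cite{FO,gfgw,hirschi}, and \cite{LO} for families. The second is Theorems 1.1 and 1.2 of \cite{vfc}. The third holds because pushforward is local over $Y$, and because $\bar\partial$ is surjective on a trivial bundle over a genus zero curve. The obstruction bundles may therefore be taken tangent to the fibers of $U\to U'$, and the Kuranishi charts are then those of the family. The fourth is a case of the product formula; see \cite{HS}. Nothing else about the construction of the invariants is used below.

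A Hamiltonian fibration over a finite complex extends to a smooth one over a neighborhood of the complex in Euclidean space \cite[Lemma 2.1]{LM}. By the Pullback property, this defines its fiberwise product $*^P_t$, for which we use the weights $q^\beta=T^{\omega(\beta)}$.

\section{Deformations of multiplications}\label{algebra section}

All algebra from here on is $\mathbb Z/2$--graded, with the usual sign rule. Let $k$ be a field of characteristic zero containing the coefficients of $*^M_t$. Let $R=\bigoplus_{j=0}^NR^j$ be a graded commutative $k$--algebra, and put $\m=\bigoplus_{j>0}R^j$. Regard
\[\T_R=R[[t]]\otimes V\]
as the module of vector fields in the variables $t^a$, with $v_a=\partial/\partial t^a$. The even elements $\xi\in\m\T_R$ form a nilpotent Lie algebra. Their exponentials $e^\xi$ are the changes of coordinates congruent to the identity modulo $\m$.

\begin{defn}
A multiplication over $R$ is an even, supercommutative, associative, unital, $R[[t]]$--bilinear product on $\T_R$ which is congruent to $*^M$ modulo $\m$. Two multiplications are equivalent if some $e^\xi$ carries one to the other. A multiplication is trivial if it is equivalent to $*^M$.

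Give $t^a$ degree $2-\deg v_a$. A multiplication is homogeneous if it has degree zero, and $e^\xi$ is homogeneous if $\xi\in R[[t]]\otimes V$ has degree two.
\end{defn}

In these terms, the main assertion of Theorem \ref{thm1} is that $*^P$ is trivial. The next lemma allows us to check this after enlarging both the base and the coefficient field.

\begin{lemma}\label{descent}
Let $R\subset R'$ be an inclusion of graded $k$--algebras as above. If a multiplication over $R$ becomes trivial over $R'$, then it is trivial. If it is also homogeneous, then it is trivialized by a homogeneous change of coordinates.
\end{lemma}

\pf
Suppose, after changing coordinates over $R$, that $*-*^M$ has coefficients in $R^{\geq j}$, and let $\theta$ be its component in $R^j$. Over $R'$, we have $*=e^\xi(*^M)$ for some $\xi$, so
\[*-*^M=\frac{e^{\Lie_\xi}-1}{\Lie_\xi}\bigl(\Lie_\xi*^M\bigr).\]
The operator on the right is congruent to the identity modulo $\m'$. So $\Lie_\xi*^M$ also has coefficients of degree at least $j$, with component $\theta$ in degree $j$. As $*^M$ is defined over $k$, this says that $\theta=\Lie_{\xi_j}*^M$, where $\xi_j$ is the component of $\xi$ with coefficients in $(R')^j$.

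Each coefficient of $\Lie_{\xi_j}*^M$ is a finite $k$--linear combination of coefficients of $\xi_j$. Applying a $k$--linear retraction $(R')^j\to R^j$, we may therefore assume that $\xi_j$ has coefficients in $R^j$. In the homogeneous case, we may also replace $\xi_j$ by its component of degree two. Now $e^{-\xi_j}(*)-*^M$ has coefficients in $R^{\geq j+1}$, and we finish by induction.
\stop

Let $p_a$ be variables with the parity of $v_a$, and give $R[[t]][p]$ the Poisson bracket with $\{p_a,t^b\}=\delta_a^b$. Identify $\T_R$ with the functions linear in $p$. A multiplication $*$ defines a homomorphism $R[[t]][p]\to(\T_R,*)$ sending $p_a$ to $v_a$. Call its kernel $I(*)$, so
\[R[[t]][p]=\T_R\oplus I(*).\]
For $\xi\in\m\T_R$, the exponential of $\{\xi,\cdot\}$ is the action of the change of coordinates $e^\xi$, and it sends $I(*)$ to $I(e^\xi*)$.

More generally, in a Poisson algebra $\mathcal Q$ over $R$, write $e^G$ for the exponential of $\{G,\cdot\}$ whenever $G\in\m\mathcal Q$ is even. These automorphisms form a group, by the Campbell--Hausdorff formula. Say that an ideal $\mathcal I$ is involutive if $\{\mathcal I,\mathcal I\}\subset\mathcal I$. The following is a formal version of the stability of Lagrangian maps; compare \cite{hertling}.

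\begin{lemma}\label{stability}
Let $\mathcal I\subset\mathcal Q$ be an involutive ideal, and let $\T\subset\mathcal Q$ be an $R$--submodule, closed under the bracket, with $\mathcal Q=\T\oplus\mathcal I$. For each even $G\in\m\mathcal Q$, there is an even $\xi\in\m\T$ so that $e^G\mathcal I=e^\xi\mathcal I$.
\end{lemma}

\pf
We have $\m^j\mathcal Q=\m^j\T\oplus\m^j\mathcal I$. If $G_j\in\m^j\mathcal Q$ has components $\xi_j$ and $G_j'$, then $e^{G_j}=e^{\xi_j}e^{G_{j+1}}e^{G_j'}$ for some $G_{j+1}\in\m^{j+1}\mathcal Q$. Iterating, $e^G=e^\xi e^{G'}$ with $\xi\in\m\T$ and $G'\in\m\mathcal I$. As $\mathcal I$ is involutive, $e^{G'}\mathcal I=\mathcal I$.
\stop

\section{Comparing the two ends of a chain}\label{ends section}

\subsection{The target $Y$}

Let $P\to B$ be a Hamiltonian fibration over a finite simply connected complex. Take $C\to S$ and $f\colon C\to B$ from Corollary \ref{holomorphic}, and let $Y\to C$ be a smooth Hamiltonian fibration isomorphic to $f^*P$.

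Choose a closed two-form on $Y$ restricting to $\omega$ on each fiber \cite[Theorem 1.1]{LM}, and a fiberwise compatible almost complex structure. The two-form defines a connection. Lifting the complex structure of $C$ to the horizontal subspaces gives an almost complex structure on $Y$ for which $Y\to C$ is holomorphic. Adding a large multiple of the K\"ahler form of $C$ to our two-form gives a taming symplectic form $\Omega$. So $Y$ is a target over $S$.

Let $D_0$ and $D_\infty$ be the parts of $Y$ over $\sigma_0$ and $\sigma_\infty$, and let $h_0,h_\infty\in H^2(Y)$ be their dual classes. Both are nonnegative on holomorphic curves. Let $F$ be the fiber of $Y$ over $s_0$. A null-homotopy of $f$ on $C_{s_0}$ identifies $F$ with $S^2\times M$, up to deformation of the symplectic form. Both $h_0$ and $h_\infty$ restrict on $F$ to the class $h$ dual to a point of $S^2$. Let $\kappa$ be the area of $[S^2]\in H_2(F)$, and use the weights
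\[q^\beta=T^{\Omega(\beta)-\kappa h_0(\beta)}\,Q_0^{h_0(\beta)}\,Q_\infty^{h_\infty(\beta)},\]
where $Q_0$ and $Q_\infty$ are formal variables. Then $q^{[S^2]}=Q_0Q_\infty$. By Locality, applied over a ball around $s_0$, and Pullback, restriction to $F$ is a homomorphism for the quantum products.

The argument for the next lemma is that of \cite{LMP,LM}, applied to our family.

\begin{lemma}\label{additive}
The restriction $H^*(P;\Q)\to V$ is surjective.
\end{lemma}

\pf
As $f\circ\sigma_0$ is constant, $D_0\cong S\times M$. Pushing $1\otimes v$ forward from $D_0$ gives a class on $Y$ which restricts to $h\otimes v$ on $F$. By the Product property, its quantum product with $h_0$ at $t=0$ restricts to $Q_0Q_\infty(1\otimes v)$. Taking coefficients, every $v\in V$ extends to $Y$, and hence to $D_\infty$. So the Serre spectral sequence of $D_\infty\to S$ degenerates. The $E_2$ page for $P\to B$ injects into this one, because $f\circ\sigma_\infty$ is injective on cohomology. So the spectral sequence for $P$ degenerates too.
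\stop

Choose extensions of the $v_a$ to $P$, with $v_0=1$, and use the same notation for their pullbacks to $Y$, $D_0$ and $D_\infty$. They restrict to $1\otimes v_a$ on $F$. By the Leray--Hirsch theorem, they form a basis for $H^*(Y)$ over $H^*(C)$, and for $H^*(D_0)$ and $H^*(D_\infty)$ over $H^*(S)$. We always take the bulk parameter to be $t=\sum t^av_a$.

Let $\K$ be the field obtained from the fraction field of $\Lambda[[Q_0,Q_\infty]]$ by adjoining $w=\sqrt{Q_0Q_\infty}$. It is a subfield of both
\[\K_0=\Lambda((Q_\infty))((w))\qquad\text{and}\qquad\K_\infty=\Lambda((Q_0))((w)).\]
Let $\A_\K$ be $H^*(Y;\K)[[t]]$ with its quantum product. Restricting to $F$, and setting $h=w$, gives a homomorphism
\[\rho\colon\A_\K\longrightarrow(\K[[t]]\otimes V,*^M)\]
which kills $H^{>0}(S)$. The subalgebra $\K[[t]][h_0]$ of $\A_\K$ is finite over the complete local ring $\K[[t]]$. So it contains a unique idempotent $e_0$ for which $h_0-w$ is $t$--adically topologically nilpotent on $e_0\A_\K$, and invertible on $(1-e_0)\A_\K$. As $\rho(h_0)=w$, we have $\rho(e_0)=1$. Define $e_\infty$ similarly, using $h_\infty$.

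\begin{prop}\label{ends}
For $i\in\{0,\infty\}$, the elements $e_iv_a$ form a basis for $e_i\A_\K$ over $H^*(S;\K)[[t]]$. So $e_i\A_\K$ defines a multiplication over $H^*(S;\K)$. After extending scalars to $\K_i$, this multiplication is equivalent to the fiberwise quantum product of $D_i\to S$.
\end{prop}

\subsection{Proof of Proposition \ref{ends}}

We take $i=0$. The proof does not use the triviality of $D_0$, so it applies equally to $i=\infty$. Whether the $e_0v_a$ form a basis can be checked at $t=0$ after a field extension, so we work over $\K_0$. Put
\[k=\Lambda((Q_\infty)),\quad R=H^*(S;k),\quad H=H^*(Y;k),\quad h=h_0,\quad D=D_0,\quad Q=Q_0Q_\infty.\]
The quantum product makes $\A=H[[t,Q]]$ an algebra over $R[[t,Q]]$, and a class $\beta$ contributes with the power $Q^{h(\beta)}$. Let $\A_w=H((w))[[t]]$ be its extension with $Q=w^2$, and let $\A^+=e_0\A_w$.

Introduce a new variable $y$, and define algebras
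\[\A'=\A[[y]]/(Q-yh),\qquad\B=\A'/\Ann(h).\]
The idea is that $\B$ interpolates between the quantum cohomology of $D$, at $y=0$, and $\A^+$.

\begin{claim}\label{B claim}
The $v_a$ form a basis for $\B$ over $R[[t,y]]$. The resulting product $*_y$ is the fiberwise product $*^D$ of $D\to S$ at $y=0$, and is $*^M$ modulo $\m$. In $\B$ we have
\[h=\psi+y+y\zeta,\]
where $\psi\in H^2(S)$ and $\zeta\in\m[[t,y]]\otimes V$.
\end{claim}

The map $(a,b)\mapsto a+(Q-yh)*b$ from $H[[t,y]]\oplus\A[[y]]$ to $\A[[y]]$ is an isomorphism modulo $y$, hence an isomorphism. So $\A'=H[[t,y]]$ as an $R[[t,y]]$--module. The divisor axiom gives
\[h*a=h\cup a+Q\,\nu(a)\]
for an $R[[t,Q]]$--linear operator $\nu$ on $\A$. For $a\in H[[t,y]]$, let $\bar\nu(a)\in H[[t,y]]$ be the class of $\nu(a)$ in $\A'$. As $Q=yh$ in $\A'$,
\[h*\bigl(a-y\bar\nu(a)\bigr)=h\cup a.\]
So the automorphism $1-y\bar\nu$ of $H[[t,y]]$ carries $\ker(h\cup\cdot)[[t,y]]$ onto $\Ann(h)$.

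Now $h\cup a$ is the pushforward of $a\rvert_D$. Restriction to $D$ is surjective, because the $v_a$ extend to $Y$. Pushforward from $D$ is injective: in the basis $v_a$ it is given by $(\sigma_0)_!\colon H^*(S)\to H^*(C)$, and pushforward along $C\to S$ is a left inverse to this. Therefore $H/\ker(h\cup\cdot)=H^*(D;k)$. This gives an isomorphism of modules $\B\cong H^*(D;k)[[t,y]]$, which modulo $y$ is restriction to $D$. So the $v_a$ form a basis.

Modulo $y$, we have $Q=0$, so only classes with $h(\beta)=0$ contribute. The neighborhood $\{|z_1|<1\}$ of $\sigma_0$ meets only the first component of each chain. So a curve with $h(\beta)=0$ which meets the part of $Y$ over this neighborhood projects to a point of $C$. Locality and Pullback now show that $*_y$ is $*^D$ at $y=0$. Also $h\equiv\psi$ modulo $y$, where $\psi$ is the first Chern class of the normal bundle of $\sigma_0$.

Finally, restrict to $F$, and set $h=y$ and $Q=y^2$. By the Product property, this gives a homomorphism $\A'\to(k[[t,y]]\otimes V,*^M)$. It kills $\m$, and it kills $\Ann(h)$ because $y$ is not a zero divisor. It sends $v_a$ to $v_a$, so it is the reduction of $\B$ modulo $\m$. So $*_y\equiv*^M$ and $h\equiv y$ modulo $\m$. Therefore $h-\psi-y$ lies in $\m\B\cap y\B=y\m\B$. This proves Claim \ref{B claim}.

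\

To compare $\B$ with $\A^+$, we present both as quotients of one Poisson algebra. Let
\[\mathcal Q=R((y))[[t,\epsilon]][p]=R((w))[[t,\epsilon]][p],\qquad\text{where }w=y(1+\epsilon).\]
In $\mathcal Q$, define $h=y(1+\epsilon)^2=w(1+\epsilon)$, so that $yh=w^2=Q$. The derivations $\partial_y$ and $\partial_h$ for the coordinates $(y,h)$ extend to $\mathcal Q$. Give $\mathcal Q$ the sum of the standard bracket in $(t,p)$ and the bracket with $\{h,y\}=y$. In the coordinates $(Q,h)$, the second bracket is given by $\{h,Q\}=Q$.

There is a homomorphism $\mathcal Q\to\A^+$, linear over $R((w))[[t]]$, sending $p_a$ to $e_0v_a$ and $\epsilon$ to $e_0(h/w-1)$. Let $\mathcal I$ be its kernel.

\begin{claim}\label{I claim}
The map $\mathcal Q\to\A^+$ is surjective, and $\epsilon$ is nilpotent in $\A^+$. The ideal $\mathcal I$ is generated by $I(*_y)$ and $h-\psi-y-y\zeta$, and the functions linear in $p$ with coefficients in $R((y))[[t]]$ form a complement to $\mathcal I$.
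\end{claim}

Let $\tilde\B=\B\otimes_{k[[t,y]]}k((y))[[t]]$. By Claim \ref{B claim}, $h/y\equiv1$ modulo $\m$ in $\tilde\B$, so there is a unique nilpotent $\epsilon\in\tilde\B$ with $(1+\epsilon)^2=h/y$. This makes $\tilde\B$ a quotient of $\mathcal Q$, and the kernel has the stated generators and complement. So it suffices to identify $\tilde\B$ with $\A^+$ as a $\mathcal Q$--algebra.

In $\tilde\B$, we have $w^2=yh=Q$. So the natural map $\A\to\B$ extends to a homomorphism $\A_w\to\tilde\B$, linear over $R((w))[[t]]$. It sends $h/w-1$ to the nilpotent element $\epsilon$, so it factors through $\A^+$.

In the other direction, $\A[[y]]=\A\otimes_{k[[t,Q]]}k[[t,Q,y]]$, and $k[[t,Q,y]]$ maps to $\mathcal Q$. So $\A\to\A^+$ extends to a homomorphism $\A[[y]]\to\A^+$. This kills $Q-yh$, and it then kills $\Ann(h)$ because $h$ is invertible in $\A^+$. It therefore induces a homomorphism $\tilde\B\to\A^+$, linear over $R((y))[[t]]$. This sends $\epsilon$ to $\epsilon$, because $h/y$ has only one square root congruent to $1$ modulo the radical.

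So $\epsilon$ is nilpotent on both sides, and both maps are linear over $\mathcal Q$. Both commute with the maps from $H$, whose image generates each side as a $\mathcal Q$--module. They are therefore inverse to each other, which proves Claim \ref{I claim}.

\begin{claim}\label{involutive claim}
The ideal $\mathcal I$ is involutive.
\end{claim}

This is the argument for spectral covers from \cite{HMT}, in the form we need. On $\A_w[\hbar]$, consider the operators
\[\hbar\,\partial/\partial t^a+v_a*\,,\qquad\hbar\,Q\partial_Q+h*\,.\]
They supercommute, by symmetry, associativity and the divisor axiom. So the algebra of differential operators generated over $R((w))[[t]][\hbar]$ by $\hbar\,\partial/\partial t^a$ and $\hbar\,Q\partial_Q$ acts on $\A_w[\hbar]$ through them. Its quotient by $\hbar$ is $\mathcal P=R((w))[[t]][p,h]$, and the commutator of lifts of $G,G'\in\mathcal P$ is $\hbar\{G,G'\}$ modulo $\hbar^2$. If $G$ and $G'$ map to zero in $\A_w$, their lifts send $\A_w[\hbar]$ into $\hbar\A_w[\hbar]$. Their commutator then sends it into $\hbar^2\A_w[\hbar]$, so $\{G,G'\}$ maps to zero in $\A_w$.

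Next, suppose that $G$ and $G'$ map to zero only in $\A^+$. Choose an even $e\in\mathcal P$ mapping to $e_0$. Then $eG$ and $eG'$ map to zero in $\A_w$, and hence so does $\{eG,eG'\}$. This bracket is $e^2\{G,G'\}$ plus multiples of $G$ and $G'$, so $\{G,G'\}$ maps to zero in $\A^+$. Thus $\mathcal I\cap\mathcal P$ is involutive. It contains a power of $\epsilon$, so it generates $\mathcal I$. This proves Claim \ref{involutive claim}.

\

We now remove $\zeta$ by automorphisms of $\mathcal Q$. Suppose that $\zeta$ has coefficients in $\m^j$, and put
\[\xi=-\int_0^y\zeta\,dy\ \in\ y\,\m^j[[t,y]]\otimes V.\]
The automorphism $e^\xi$ fixes $y$. It replaces $*_y$ by another product with coefficients in $R[[t,y]]$, and with the same value at $y=0$. As $\{\xi,h\}=-y\,\partial_y\xi=y\zeta$,
\[e^\xi(h-\psi-y-y\zeta)=h-\psi-y-y\zeta'\qquad\text{with }\zeta'\in\m^{j+1}[[t,y]]\otimes V.\]
After finitely many steps, we obtain an even $G\in\m\mathcal Q$ so that $\mathcal I_1=e^{-G}\mathcal I$ is generated by $h-\psi-y$ and $I(*'_y)$, where $*'_y$ is a product equal to $*^D$ at $y=0$. This ideal is involutive, and has the same complement as $\mathcal I$ in Claim \ref{I claim}.

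Let $c_{ab}^d$ be the structure constants of $*_y'$. Then $\mathcal I_1$ contains
\[\Bigl\{h-\psi-y,\ p_ap_b-\sum_dc_{ab}^dp_d\Bigr\}=-y\sum_d(\partial_yc_{ab}^d)\,p_d.\]
This element lies in the complement, so it is zero. Therefore $*_y'$ is independent of $y$, and
\[\mathcal I_1=\bigl(I(*^D),\ h-\psi-y\bigr).\]

It remains to change from the variable $y$ to the variable $w$. Let $\T\subset\mathcal Q$ be the module of functions linear in $p$ with coefficients in $R((w))[[t]]$. It is closed under the bracket. The function
\[h-\psi-y=w(1+\epsilon)-w(1+\epsilon)^{-1}-\psi\]
is a unit times $\epsilon-\epsilon_0$, for some $\epsilon_0\in\m((w))$. So $\T$ is a complement to $\mathcal I_1$, and $\mathcal Q/\mathcal I_1$ is $\T$ with the product $*^D$. Lemma \ref{stability} now gives an even $\xi\in\m\T$ with
\[\mathcal I=e^G\mathcal I_1=e^\xi\mathcal I_1.\]
This $e^\xi$ preserves $\T$, and acts on the subalgebra $R((w))[[t]][p]$ as a change of the coordinates $t$ over $R((w))=H^*(S;\K_0)$. So $\T$ is a complement to $\mathcal I$, which means that the $e_0v_a$ form a basis for $\A^+$ over $R((w))[[t]]$. In this basis, the product on $\A^+=\mathcal Q/\mathcal I$ is $e^\xi(*^D)$. This completes the proof of Proposition \ref{ends}.
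\stop

\section{Rigidity of quantum cohomology}\label{final section}

The space $B\Ham(M,\omega)$ is simply connected, so it has a CW model whose $1$--skeleton is a point. Every Hamiltonian fibration over a finite complex is therefore pulled back from one over a finite simply connected complex. The conclusions of our three theorems are preserved by pullback, so we may assume that $B$ is simply connected. Changing the extensions of the $v_a$ amounts to a linear change of coordinates congruent to the identity modulo $\m$, so we may use the extensions chosen after Lemma \ref{additive}.

\

\noindent\emph{Proof of Theorem \ref{thm1}: }
We first show that $e_0=e_\infty$. By Proposition \ref{ends}, the restriction of $\rho$ to $e_0\A_\K$ is reduction modulo $H^{>0}(S)$, so its kernel is nilpotent. The idempotent $e_0(1-e_\infty)$ lies in this kernel, and is therefore zero. Similarly $e_\infty(1-e_0)=0$. So the two ends of the chain define the same multiplication $*^+$ over $H^*(S;\K)$.

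The fibration $D_0\to S$ is pulled back from a point, so its fiberwise product is $*^M$. Proposition \ref{ends} shows that $*^+$ is trivial over $H^*(S;\K_0)$. By Lemma \ref{descent}, it is trivial over $H^*(S;\K)$, and hence over $H^*(S;\K_\infty)$. Proposition \ref{ends} then shows that the fiberwise product of $D_\infty\to S$ is trivial over $H^*(S;\K_\infty)$.

By the Pullback property, this last product is obtained from $*^P$ by extending scalars along
\[(f\circ\sigma_\infty)^*\colon H^*(B;\Lambda)\longrightarrow H^*(S;\K_\infty).\]
This map is injective, so Lemma \ref{descent} shows that $*^P$ is trivial. Let $\phi$ be a change of coordinates carrying $*^P$ to $*^M$. Setting $t=0$ gives the last assertion.
\stop

\noindent\emph{Proof of Theorem \ref{thm2}: }
Only classes with $c_1(\beta)=0$ contribute, so $*^P$ is homogeneous. By Lemma \ref{descent}, we may take $\phi$ to be homogeneous. Then $d\phi$ preserves degrees at $t=0$, and $\tau=\phi(0)$ has degree two in $\m\otimes V$. As $H^1(B)=0$, $\tau$ lies in $H^2(B)\otimes1$. The quantum product does not depend on the coefficient of $1$ in its parameter, so $*^M_\tau=*^M_0$.
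\stop

\noindent\emph{Proof of Theorem \ref{thm3}: }
Now $*^M_t$ is the cup product. It is independent of $t$ and defined over $\Q$, so we may use Lemma \ref{descent} with $k=\Q$. Let $\Lambda_0\subset\Lambda$ be the ring of series with nonnegative exponents. The product $*^P$ has coefficients in $H^*(B;\Lambda_0)$, and is trivial over $H^*(B;\Lambda)$ by Theorem \ref{thm1}. By Lemma \ref{descent}, it is trivial over $H^*(B;\Lambda_0)$.

Discard the positive powers of $T$. This turns $*^P$ into the cup product of $P$, which is therefore a trivial multiplication over $H^*(B;\R)$. It is homogeneous and defined over $\Q$, so a further application of Lemma \ref{descent} trivializes it by a homogeneous $\phi$ over $H^*(B;\Q)$. At $t=0$, the derivative $d\phi$ is the required isomorphism of graded algebras.

The coupling class $c$ is the extension of $[\omega]$ for which the fiber integral $\int_Mc^{n+1}$ vanishes. Our isomorphism commutes with restriction to a fiber, so it sends $c$ to $1\otimes[\omega]+b\otimes1$, for some $b\in H^2(B;\R)$. Then
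\[0=\int_Mc^{n+1}=(n+1)\,b\int_M\omega^n.\]
So $b=0$, and $c^{n+1}=1\otimes[\omega]^{n+1}=0$.
\stop

\begin{remark}
The change of coordinates $\phi$ is not unique. We do not claim that it preserves the Poincar\'e pairing or the flat coordinates, and the proof says nothing about invariants of higher genus.
\end{remark}

\end{document}
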